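# Sharp enhanced dissipation without a contact structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tao and Zworski proved that advection–diffusion along a contact Anosov flow relaxes in $L^2$ like $C\nu^{-K}e^{-\beta t}$. In dimension three we remove the contact hypothesis and determine the best possible ratio $K/\beta$. This gives a cutoff at an explicit multiple of $\log(1/\nu)$. In any dimension, we prove that every exponentially mixing $C^{1,\alpha}$ incompressible flow has dissipation time of order $\log(1/\nu)$. The previous general bound was $\log^2(1/\nu)$.

## 1. Introduction

Let $M$ be a closed connected Riemannian manifold with normalized volume $m$. Let $X$ be a divergence-free vector field with flow $\varphi_t$. Write $S_t$ for the solution operator of
$$\partial_tu+Xu=\nu\Delta u,$$
and $U_t$ for the unitary solution operator at $\nu=0$. With $\|\cdot\|$ the $L^2(m)$ norm, put
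$$N_\nu(t)=\sup\Big\{\|S_tf\|:\ \|f\|=1,\ \int f\,dm=0\Big\},\qquad L=\log(1/\nu).$$
The *dissipation time* is the first $t$ with $N_\nu(t)\le 1/2$.

### Previous results

For contact Anosov flows, Tao and Zworski [TZ], building on [DZ], proved
$$N_\nu(t)\le C\nu^{-K}e^{-\beta t}.\tag{1.1}$$
Here $\beta$ is any number below both the mixing rate and half the minimal growth rate of the unstable Jacobian. The exponent $K$ is unspecified. It follows that the dissipation time has the optimal order $L$.

For general exponentially mixing flows, the best known bound on the dissipation time is $O(L^2)$, due to Coti Zelati–Delgadino–Elgindi [CDE] and Feng–Iyer [FI]. Whether $O(L)$ holds for sufficiently regular flows is discussed as an open problem in [CIRS, §1.4]. The order $L$ is known for a particular Lipschitz flow [ELM], for several classes of random flows [BBP, CIS, Me], and under a stronger, intrinsically random mixing hypothesis [ACF].

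In discrete time, the sharp constant in the dissipation time is known for toral automorphisms [FW]. Logarithmic upper and lower bounds are known for Anosov maps with regular foliations [FNW].

### New results

For an Anosov flow in dimension three, let $J_t(p)=|d\varphi_t|_{E^u(p)}|$ and define
$$\chi=\int\log J_1\,dm,\qquad \lambda=\min_\mu\int\log J_1\,d\mu,\qquad c_*=\max\Big\{\frac1\chi,\ \frac1{2\lambda}\Big\}.$$
The minimum is over invariant probability measures. Thus $\chi$ is the entropy of the volume, $\lambda$ is the smallest positive Lyapunov exponent of an invariant measure, and $0<\lambda\le\chi$.

**Theorem A.** *Let $\dim M=3$ and let $X$ generate a $C^\infty$, volume-preserving, topologically mixing Anosov flow.*

1. *For every $c>c_*$ there are $\beta,\nu_0>0$ such that*
$$N_\nu(t)\le \nu^{-c\beta}e^{-\beta t}\qquad(t\ge0,\ 0<\nu<\nu_0).$$
2. *For every $0<c<c_*$, $N_\nu(cL)\to1$ as $\nu\to0$.*

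So (1.1) holds without a contact structure, and the infimum of the admissible ratios $K/\beta$ is exactly $c_*$. The norm $N_\nu$ drops from $1$ to $0$ at time $(c_*+o(1))L$. This is new also for geodesic flows. For hyperbolic surfaces, $c_*=1$. The term $1/(2\lambda)$ dominates if one slows such a flow by a factor $3$ in a thin neighbourhood of a closed orbit.

The mixing hypothesis is necessary. Without it the flow is a constant-time suspension and has a nonconstant $C^1$ eigenfunction, so (2.2) below gives $N_\nu(t)\ge1-C\sqrt{\nu t}$.

The second theorem assumes no hyperbolicity, and allows any dimension and time-dependent fields. We then write $S_{t,s}$ and $U_{t,s}$ for the solution operators from time $s$ to time $t$.

**Theorem B.** *Let $X_t$ be divergence-free, measurable in $t$, and bounded in $C^{1,\alpha}(M)$ for some $\alpha\in(0,1]$. Suppose that for some $\gamma>0$ and all mean-zero $f$,*
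$$\|U_{t,s}f\|_{H^{-1}}\le Ce^{-\gamma(t-s)}\|f\|_{H^1}\qquad(t\ge s\ge0).\tag{1.2}$$
*Then there is $c>0$ such that, for small $\nu$ and all mean-zero $f$,*
$$\|S_{t,s}f\|\le 2e^{-c(t-s)/L}\|f\|\qquad(t\ge s\ge0).$$
*The dissipation time is comparable to $L$.*

By mollification, exponential decay of correlations for Hölder observables implies (1.2). Theorem B therefore extends the optimal dissipation time of [TZ] to all smooth exponentially mixing flows, including the autonomous flow on $\mathbb T^3$ constructed in [JZ].

The rate $\beta$ in Theorem A is not explicit, so for contact flows we do not enlarge the range of rates in [TZ]. Theorem B does not give a $\nu$-independent rate and does not cover merely Lipschitz fields.

**Conventions.** We put $h=\sqrt\nu$. Constants never depend on $\nu$. A constant in an exponent, as in $e^{Ct}$, depends only on $M$ and $X$. Functions on $M$ are real.

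## 2. Proof of Theorem B

For $u(t)=S_tf$ we have
$$\|u(t)\|^2+2\nu\int_0^t\|\nabla u\|^2\,ds=\|f\|^2,\tag{2.1}$$
$$\|S_tf-U_tf\|^2\le\frac\nu2\int_0^t\|\nabla U_sf\|^2\,ds.\tag{2.2}$$
For (2.2), put $v=U_tf$ and note that $\frac{d}{dt}\|u-v\|^2=-2\nu\langle\nabla u,\nabla u-\nabla v\rangle\le\frac\nu2\|\nabla v\|^2$.

Since $\|\nabla U_sf\|\le e^{Cs}\|\nabla f\|$, applying (2.2) to a fixed smooth $f$ gives the known lower bound of order $L$ for the dissipation time.

The upper bound rests on the next lemma. Its point is that the dissipated energy is not multiplied by the length of the time interval.

**Lemma 2.1.** *There is $c_0>0$ such that for $0\le t-s\le c_0L$,*
$$\|S_{t,s}f-U_{t,s}f\|^2\le\|f\|^2-\|S_{t,s}f\|^2+C\nu^{\alpha/8}\|f\|^2.$$

*Proof.* Take the time interval to be $[0,T]$, and $\|f\|=1$. The function $w(t)=u(t)\circ\varphi_t$ is a weak solution of
$$\partial_tw=\nu\operatorname{div}(a_t\nabla w),\qquad w(0)=f,$$
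where $a_t$ is the pullback of the inverse metric by $\varphi_t$. Fix a finite atlas in which $m$ is Lebesgue measure. By Gronwall's inequality, in these charts and for $t\le T$,
$$E^{-1}\le a_t\le E,\qquad\|a_t\|_{C^\alpha}\le E,\qquad E=Ce^{CT}.$$
By (2.1), $\|w\|\le1$ and $\nu\int_0^T\|\nabla w\|^2\le CE$.

Let $r=\nu^{1/4}$. Choose smooth $\omega_j$, each supported in a coordinate ball of radius $r$ centred at a point $x_j$, with $\sum\omega_j^2=1$ and $\sum|\nabla\omega_j|^2\le Cr^{-2}$. Put $a^j=a_t(x_j)$, and solve on $\mathbb R^{\dim M}$
$$\partial_tv_j=\nu\operatorname{div}(a^j\nabla v_j),\qquad v_j(0)=\omega_jf.$$
The difference $e_j=\omega_jw-v_j$ vanishes at $t=0$ and satisfies
$$\partial_te_j=\nu\operatorname{div}(a^j\nabla e_j+p_j)-\nu q_j,$$
where
$$p_j=\omega_j(a_t-a^j)\nabla w-w\,a^j\nabla\omega_j,\qquad q_j=\nabla\omega_j\cdot a_t\nabla w.$$
Hence $\frac d{dt}\|e_j\|^2\le\nu E\|p_j\|^2+\nu^2\|q_j\|^2+\|e_j\|^2$. Moreover,
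$$\sum\|p_j\|^2\le CE^2\big(r^{2\alpha}\|\nabla w\|^2+r^{-2}\big),\qquad\sum\|q_j\|^2\le CE^2r^{-2}\|\nabla w\|^2.$$
If $T\le c_0L$ with $c_0$ small, it follows that
$$\sum\|e_j(T)\|^2\le Ce^{CT}(r^{2\alpha}+\nu r^{-2})\le C\nu^{\alpha/4}.$$

The function $v_j(T)$ is obtained from $\omega_jf$ by a Fourier multiplier with values $\mu\in(0,1]$. Since $(1-\mu)^2+\mu^2\le1$,
$$\|v_j(T)-\omega_jf\|^2+\|v_j(T)\|^2\le\|\omega_jf\|^2.$$
Summing over $j$ gives $\|w(T)-f\|^2+\|w(T)\|^2\le1+C\nu^{\alpha/8}$. Composition with $\varphi_T^{-1}$ proves the lemma. ∎

*Proof of Theorem B.* Let $T=2L/\gamma$. Let $u$ be a mean-zero solution with $\|u(s_0)\|=1$. By (2.1) there are $s\in[s_0,s_0+1]$ and $t\in[s_0+T+1,s_0+T+2]$ at which $\|\nabla u\|^2\le1/\nu$. By (1.2),
$$|\langle U_{t,s}u(s),u(t)\rangle|\le Ce^{-\gamma T}\nu^{-1}=C\nu.$$

Split $[s,t]$ into $n$ intervals $[t_i,t_{i+1}]$ of length at most $c_0L$, with $n$ independent of $\nu$. Then
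$$u(t)-U_{t,s}u(s)=\sum_iU_{t,t_{i+1}}\big(u(t_{i+1})-U_{t_{i+1},t_i}u(t_i)\big).$$
Lemma 2.1 and Cauchy–Schwarz give
$$\|u(t)\|^2+\|u(s)\|^2-C\nu\le\|u(t)-U_{t,s}u(s)\|^2\le n\big(\|u(s)\|^2-\|u(t)\|^2\big)+C\nu^{\alpha/8}.$$
For small $\nu$ this yields $\|u(s_0+T+2)\|^2\le n/(n+1)$, uniformly in $s_0$. Iteration proves the theorem. ∎

## 3. Anosov flows in dimension three

From now on $X$ is as in Theorem A. We use the following published results.

* **(F1)** For every $\theta<1$, the weak stable and unstable bundles are $C^{1+\theta}$ [HK], and $E^u\oplus E^s$ is $C^\theta$ [FH]. Hence $E^u$ and $E^s$ are $C^\theta$.
* **(F2)** A volume-preserving Anosov flow in dimension three is topologically mixing if and only if $E^u\oplus E^s$ is not tangent to a $C^1$ foliation [Pl].
* **(F3)** A smooth topologically mixing flow of this kind mixes exponentially on Hölder observables [TsZ]. So (1.2) holds for $X$ and, by duality, for $-X$.
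* **(F4)** For each $\delta>0$ there is $\rho>0$ with $m\{|\log J_t-\chi t|>\delta t\}\le Ce^{-\rho t}$ for $t\geq 0$ [Ki, Wa].

We also use standard facts [FiH]. The volume is ergodic. Strong leaves are smooth and depend continuously on the base point in the $C^\infty$ topology. The function $\log J_t$ is the orbit integral of a Hölder function, so it has bounded distortion, and $J_t\ge c_\delta e^{(\lambda-\delta)t}$ for $\delta>0$ and $t\ge0$. By volume preservation,
$$|d\varphi_t|_{E^s(p)}|^{-1}\asymp\|d\varphi_t(p)\|\asymp\|d\varphi_t(p)^{-1}\|\asymp J_t(p)\qquad(t\ge0).\tag{3.1}$$
In particular, $X$ and $-X$ have the same $\chi$ and $\lambda$.

To prove part 1 of Theorem A we may pass to a connected finite cover. This preserves $\chi$, $\lambda$ and, by (F2), mixing. We therefore assume in §§3–5 that $E^u$ and $E^s$ are spanned by unit vector fields $e_u$ and $e_s$. Put
$$\|F\|_u=\|F\|+\|e_uF\|,\qquad\|G\|_s=\|G\|+\|e_sG\|.$$

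The rest of this section describes the temporal distance function, which is central to Dolgopyat's method [Do]. The functions $a_p,b_p$ below are versions of Tsujii's templates [Ts]. The alternative in Lemma 3.2 follows ideas of [FH] and [TsZ].

### Flow boxes

By (F1), $M$ is covered by finitely many boxes with $C^{1+3/4}$ coordinates $(x,y,z)$ such that:

* $X=\partial_z$, and $m=\varrho(x,y)\,dx\,dy\,dz$ with $\varrho\in C^{3/4}$;
* $e_u$ and $e_s$ are positive multiples of $\partial_x+A(x,y)\partial_z$ and $\partial_y+B(x,y)\partial_z$, with $A,B$ continuous.

The sets $\{x=\text{const}\}$ are weak stable plaques. For a square $Q=[x_0,x_0+r]\times[y_0,y_0+r]$ and $(x,y)\in Q$, define
$$\Psi_Q(x,y)=\oint_{\partial([x_0,x]\times[y_0,y])}A\,dx+B\,dy.$$

### Adapted charts

Let $\gamma^u_p,\gamma^s_p$ be the oriented unit-speed strong leaves through $p$. Define
$$\iota_p(\xi,\eta,\zeta)=\varphi_\zeta\Big(\exp_p\big(\exp_p^{-1}\gamma_p^u(\xi)+\exp_p^{-1}\gamma_p^s(\eta)\big)\Big).$$
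These are uniformly smooth charts of fixed size, depending continuously on $p$. In them $X=\partial_\zeta$, and the $\xi$- and $\eta$-axes are the strong leaves through $p$. Let $v(p)$ be the density of $m$ at the origin. Define $b_p$ and $a_p$ by
$$E^u\oplus E^s=\begin{cases}\ker(d\zeta-b_p(\xi)\,d\eta)&\text{at }(\xi,0,0),\\ \ker(d\zeta-a_p(\eta)\,d\xi)&\text{at }(0,\eta,0).\end{cases}$$
They vanish at $0$, are uniformly $C^{3/4}$, and depend continuously on $p$ in the uniform norm.

**Lemma 3.1.** *Let $Q$ be as above and $p=(x_0,y_0,0)$. There are positive $l_1,l_2\asymp1$ such that on $Q$,*
$$\Psi_Q(x,y)=\eta\,b_p(\xi)-\xi\,a_p(\eta)+O(r^{9/4}),\qquad\xi=l_1(x-x_0),\quad\eta=l_2(y-y_0).$$

*Proof.* The map from $(x,y)$ to the first two adapted coordinates is uniformly $C^{1+3/4}$. Its differential at $p$ is diagonal, with entries $l_1,l_2$. On $Q$ it differs from its linearization by $O(r^{7/4})$.

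The difference $\zeta-z$ is a $C^1$ function of $(x,y)$. So $\Psi_Q$ is the signed sum of the increments of $\zeta$ along strong leaves over the four sides of the rectangle. The two sides through $(x_0,y_0)$ contribute zero.

Consider the strong stable leaf through $(\xi',0,0)$, where $|\xi'|\le Cr$. Parametrize it by the second coordinate, and let $Z$ be its third coordinate. Then $Z(0)=0$ and $Z'(0)=b_p(\xi')$. The weak stable foliation is $C^1$, so over a fixed interval this leaf stays within $Cr$ of the plane $\{\xi=0\}$. On that plane $E^s=\mathbb R\partial_\eta$. Hence $|Z'|\le Cr^{3/4}$. Since $|Z'''|\le C$, interpolation gives $|Z''|\le Cr^{3/8}$.

The side $\{x\}\times[y_0,y]$ therefore contributes $\eta'b_p(\xi')+O(r^{19/8})$, where $\xi'-\xi$ and $\eta'-\eta$ are $O(r^{7/4})$. Replacing $(\xi',\eta')$ by $(\xi,\eta)$ costs $O(r^{5/2}+r^{37/16})$. The remaining side is treated symmetrically. ∎

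For an interval $I$, let $\operatorname{osc}(b,I)$ be the uniform distance on $I$ from $b$ to the affine functions.

**Lemma 3.2.** *At least one of the following holds.*

* (a) *There are $D,r_1>0$ with $D^{-1}|I|\le\operatorname{osc}(b_p,I)\le D|I|$ for all $p$ and all intervals $I\subset[0,r_1]$.*
* (b) *The same holds for $a_p$.*
* (c) *There is a constant $\Theta\ne0$ with $\eta b_p(\xi)-\xi a_p(\eta)=\Theta v(p)\xi\eta+O(r^{5/2})$, uniformly in $p$ and $\xi,\eta\in[0,r]$.*

*Proof.* **Change of chart.** Let $q=\varphi_t(\gamma_p^u(\xi_0))$, with $|t|\le1$ and $\xi_0$ small. The map $\iota_q^{-1}\varphi_t\iota_p$ is uniformly smooth, preserves the first axis, and has the form
$$\big(\Phi^1(\xi,\eta),\ \Phi^2(\xi,\eta),\ \zeta+\Phi^3(\xi,\eta)\big).$$
Invariance of $E^u\oplus E^s$ gives
$$b_p(\xi)=\Phi^2_\eta(\xi,0)\,b_q(\Phi^1(\xi,0))-\Phi^3_\eta(\xi,0).\tag{3.2}$$
Put $\mu=\Phi^2_\eta(\xi_0,0)\asymp1$ and $r'=\Phi^1(\xi_0+r,0)$. On $[\xi_0,\xi_0+r]$ we have $\Phi^1(\xi,0)=(r'/r)(\xi-\xi_0)+O(r^2)$. Since $b_q\in C^{3/4}$ and $b_q(0)=0$, (3.2) implies
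$$\operatorname{osc}(b_p,[\xi_0,\xi_0+r])=\mu\operatorname{osc}(b_q,[0,r'])+O(r^{3/2}).\tag{3.3}$$
When $\xi_0=0$ we also have, with $J=J_t(p)$,
$$r'=Jr(1+O(r)),\qquad v(p)=J\mu\,v(q).\tag{3.4}$$

**An invariant of unstable segments.** For a short segment $W=\gamma^u_p([0,r])$, define
$$w(W)=\frac{\operatorname{osc}(b_p,[0,r])}{r\,v(p)}=O(r^{-1/4}).$$
By (3.3) and (3.4), $|w(\varphi_tW)-w(W)|\le C|W|^{1/2}$ for $|t|\le1$. Unstable lengths contract exponentially in backward time. Hence
$$w_\infty(W)=\lim_{t\to\infty}w(\varphi_{-t}W)$$
exists for every unstable segment, locally uniformly. The limit is continuous and flow-invariant, and $|w-w_\infty|\le C|W|^{1/2}$ on short segments.

Every segment flows to one of length $1$, so $w_\infty$ attains its maximum and minimum. If the minimum is positive, (3.3) with $t=0$ gives (a).

Suppose instead that $w_\infty(W_0)=0$. For a subsegment $W\subset W_0$, bounded distortion keeps $|\varphi_{-t}W|/|\varphi_{-t}W_0|$ bounded below. Using (3.3) with $t=0$ and the monotonicity of $\operatorname{osc}$ in the interval, we get $w_\infty(W)=0$.

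Points with dense forward orbit form a dense union of weak stable leaves, so one lies in the interior of $W_0$. Thus every unstable segment is a limit of subsegments of the curves $\varphi_tW_0$. Consequently $w_\infty\equiv0$, and $\operatorname{osc}(b_p,[0,r])\le Cr^{3/2}$.

The slopes of best affine approximations on $[0,r]$ and $[0,\tilde r]$, for $r/2\le \tilde r\le r$, then differ by $O(r^{1/2})$. Summing over dyadic scales gives
$$b_p(\xi)=b_p'\,\xi+O(\xi^{3/2})\qquad(\xi\ge0),$$
uniformly in $p$. In particular, $b_p'$ is continuous in $p$.

**The remaining case.** If both (a) and (b) fail, the same expansion holds for $a_p$. Take $\xi_0=0$, and differentiate (3.2) and its analogue for $a_p$ at $0$:
$$b_p'=J\mu\,b_q'-\Phi^3_{\xi\eta}(0,0),\qquad a_p'=J\mu\,a_q'-\Phi^3_{\xi\eta}(0,0).$$
By (3.4), the continuous function $\Theta=(b_p'-a_p')/v(p)$ is flow-invariant, hence constant. This gives the expansion in (c).

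If $\Theta=0$, Lemma 3.1 gives $\oint_{\partial Q}A\,dx+B\,dy=O(r^{9/4})$ for all squares of side $r$. By subdivision these integrals vanish, and then so do the integrals over all coordinate rectangles. Thus $A\,dx+B\,dy=dg$ for a $C^1$ function $g$. The level sets of $z-g$ are tangent to $E^u\oplus E^s$, contradicting (F2). ∎

## 4. A div–curl estimate

The next proposition says that regularity of $F$ along $E^u$ and of $G$ along $E^s$ makes their high frequencies almost orthogonal. It takes the place of the contact structure.

**Proposition 4.1.** *There is $\kappa>0$ such that for $F,G\in H^1(M)$ and $R\ge1$,*
$$|\langle F,G\rangle|\le CR^{-\kappa}\|F\|_u\|G\|_s+CR\min\big\{\|F\|_{H^{-1}}\|G\|,\ \|F\|\|G\|_{H^{-1}}\big\}.$$

We first prove an oscillatory integral bound. The exponent $\kappa>0$ may decrease from line to line.

**Lemma 4.2.** *Let $a,b:[0,1]\to\mathbb R$ be continuous, with $D^{-1}|I|\le\operatorname{osc}(b,I)\le D|I|$ for all intervals $I\subset[0,1]$. The operator $\mathcal K$ on $L^2[0,1]$ with kernel $e^{i\Lambda(yb(x)-xa(y))}$ satisfies $\|\mathcal K\|\le C|\Lambda|^{-\kappa}$, where $C$ and $\kappa>0$ depend only on $D$.*

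*Proof.* We may assume that $\Lambda$ is large and positive. We have
$$\|\mathcal K\|^4\le\operatorname{tr}(\mathcal K^*\mathcal K)^2=\int e^{i\Lambda[t(b(x+s)-b(x))-s(a(y+t)-a(y))]}\,dx\,dy\,ds\,dt,$$
where all arguments of $a,b$ lie in $[0,1]$. For fixed $s,t$ this is a product of an $x$-integral and a $y$-integral. Bound the latter by $1$ and apply Cauchy–Schwarz:
$$\|\mathcal K\|^8\le4\int_{[-1,1]^2}\Big|\int e^{i\Lambda t(b(x+s)-b(x))}dx\Big|^2ds\,dt.$$
Majorize $\mathbf 1_{[-1,1]}(t)$ by an integrable function whose Fourier transform is supported in $[-1,1]$. This gives
$$\|\mathcal K\|^8\le C\,\big|\{(x,x',s)\in\Omega:\ |H|\le1/\Lambda\}\big|,\tag{4.1}$$
where
$$H(x,x',s)=b(x+s)-b(x)-b(x'+s)+b(x')$$
and $\Omega$ is the convex polytope on which $H$ is defined.

*Claim.* There is an integer $n=n(D)\ge2$ with the following property. If a cube in $\Omega$ of side $d$, parallel to the axes, is cut into $n^3$ equal subcubes, then $|H|\ge d/(8D)$ on one of them.

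Let $H_*$ be the maximum of $|H|$ on the cube. Every interval $I$ of length $d$ contains points $c-e,c,c+e$ with
$$|b(c+e)-2b(c)+b(c-e)|\ge\operatorname{osc}(b,I)\ge d/D.$$
To find them, subtract the chord from $b$, let $c$ maximize the modulus of the difference, and let $e$ be the distance from $c$ to the nearer endpoint. Take $I=[x_1+s_1,x_1+s_1+d]$, where $(x_1,x_1',s_1)$ is the lowest corner of the cube. The displayed second difference is then a mixed difference of $H$, with step $e$ in $x$ and in $s$, at four points of the cube. So $H_*\ge d/(4D)$.

Next let $\ell_I$ be a best affine approximation to $b$ on an interval $I$. For $I'\subset I$, comparison through dyadic scales shows that the slopes of $\ell_I$ and $\ell_{I'}$ differ by at most $C(1+\log(|I|/|I'|))$. Hence
$$|(b-\ell_I)(x)-(b-\ell_I)(x')|\le C(|I|\,|x-x'|)^{1/2}\qquad(x,x'\in I).$$
On the cube, $H$ is therefore an affine function plus a remainder of size $O(d)$ and $C^{1/2}$ seminorm $O(d^{1/2})$. The affine part is $O(H_*)$ on the cube, so its gradient is $O(H_*/d)$. Thus $H$ varies by at most $CH_*n^{-1/2}$ on each subcube. For large $n$, a subcube containing a maximum point of $|H|$ proves the claim.

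Now tile space by cubes of side $\Lambda^{-1/2}$. Those contained in $\Omega$ cover all of $\Omega$ except a set of measure $O(\Lambda^{-1/2})$. Subdivide them repeatedly. While the side exceeds $8D/\Lambda$, the claim lets us discard a fraction $n^{-3}$ of each remaining cube without meeting the set in (4.1). This can be done at least $\frac{\log\Lambda}{2\log n}-C$ times. That set therefore has measure $O(\Lambda^{-\kappa})$. ∎

**Lemma 4.3.** *For large $|k|$ and every square $Q=I\times I'$ of side $r=|k|^{-9/20}$ in a flow box,*
$$\Big|\iint_Qe^{ik\Psi_Q(x,y)}f(y)g(x)\,dx\,dy\Big|\le C|k|^{-\kappa}\,r\,\|f\|_{L^2(I')}\|g\|_{L^2(I)}.$$

*Proof.* Rescale $Q$ to the unit square. By Lemma 3.1 the phase becomes
$$\Lambda\big(yb(x)-xa(y)\big)+O(|k|^{-1/80}),\qquad|\Lambda|=|k|r^2=|k|^{1/10},$$
where $b(x)=l_2b_p(l_1rx)/r$ and $a(y)=l_1a_p(l_2ry)/r$. The error changes the operator norm by $O(|k|^{-1/80})$.

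In cases (a) and (b) of Lemma 3.2, apply Lemma 4.2, exchanging the variables in case (b). In case (c), the phase is $\Lambda l_1l_2\Theta v(p)xy+O(|k|^{-1/80})$. Plancherel's theorem then bounds the main term by $C|\Lambda|^{-1/2}$. ∎

*Proof of Proposition 4.1.* By time reversal it suffices to prove the bound with $\|F\|_{H^{-1}}\|G\|$. We may assume that $R$ is large. By a smooth partition of unity, we may also assume that $F,G$ are supported in a fixed compact subset of a flow box. Extend them by zero to $\mathbb R^3$.

Let $F_k,G_k$ be their Fourier transforms in $z$. With norms in $L^2(dx\,dy)$, put
$$\mathcal F(k)=\|F_k\|+\|(\partial_x+ikA)F_k\|,\qquad\mathcal G(k)=\|G_k\|+\|(\partial_y+ikB)G_k\|.$$
Then $\|\mathcal F\|_{L^2(dk)}\le C\|F\|_u$ and $\|\mathcal G\|_{L^2(dk)}\le C\|G\|_s$.

For $|k|\ge R$, tile the plane by squares $Q$ of side $r=|k|^{-9/20}$. On each square meeting the supports, the one-dimensional Poincaré inequality gives a function $f_Q(y)$ with
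$$\Big\|F_k-e^{-ik\int_{x_0}^xA(x',y)dx'}f_Q(y)\Big\|_{L^2(Q)}\le r\,\|(\partial_x+ikA)F_k\|_{L^2(Q)}$$
and $r^{1/2}\|f_Q\|\le\|F_k\|_{L^2(Q)}$. In the same way, $G_k$ is approximated by $e^{-ik\int_{y_0}^yB(x,y')dy'}g_Q(x)$.

The difference of these two phases is $k\Psi_Q$, up to a function of $x$ plus a function of $y$. Also, $\varrho$ is constant on $Q$ up to $O(r^{3/4})$. Apply Lemma 4.3 and sum over $Q$ by Cauchy–Schwarz:
$$\Big|\iint F_k\overline{G_k}\,\varrho\,dx\,dy\Big|\le C|k|^{-\kappa}\mathcal F(k)\mathcal G(k).$$
So the frequencies $|k|\ge R$ contribute $O(R^{-\kappa}\|F\|_u\|G\|_s)$ to $\langle F,G\rangle$.

Let $P_z$ project onto $|k|\le R$. Let $P_x,P_y$ project onto frequencies of modulus at most $R^2$ in $x$ and $y$. We have
$$\|\partial_xP_zF\|\le CR\|F\|_u,\qquad\|\partial_yP_zG\|\le CR\|G\|_s.$$
Write $\varrho=\varrho_1+O(R^{-3/4})$ with $\|\varrho_1\|_{C^1}\le CR$. It follows that
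$$\|(1-P_x)(\varrho P_zF)\|\le CR^{-3/4}\|F\|_u,\qquad\|(1-P_y)P_zG\|\le CR^{-1}\|G\|_s.$$
Therefore
$$\langle F,G\rangle=\int F\,(P_xP_yP_zG)\,dm+O(R^{-\kappa}\|F\|_u\|G\|_s).$$
After multiplication by a fixed cutoff equal to $1$ on the support of $F$, the function $P_xP_yP_zG$ has $H^1(M)$ norm at most $CR^2\|G\|$. The integral is thus at most $CR^2\|F\|_{H^{-1}}\|G\|$ in modulus. Rename $R^2$ as $R$. ∎

## 5. Proof of Theorem A, part 1

The operator $S_t$ preserves positivity and means, and $S_t^*$ is the solution operator for $-X$. Solutions satisfy $\frac d{dt}\|\nabla u\|^2+2\nu\|\Delta u\|^2\le C\|\nabla u\|^2$. Together with (2.1), this gives
$$\|S_tf\|_{H^1}^2+\nu\int_0^t\|S_sf\|^2_{H^2}ds\le Ce^{Ct}\|f\|^2_{H^1},\qquad\|S_tf\|_{H^1}\le Ch^{-1}\|f\|\quad(t\ge1).\tag{5.1}$$

### Regularity along the unstable direction

**Lemma 5.1.** *For $0<\theta<1$, $t\ge0$ and $f\in H^1$,*
$$\|e_uS_tf\|\le\|J_t^{-1}e_uf\|+C_\theta e^{Ct}h^\theta\|f\|_{H^1}.$$

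*Proof.* By (F1) and mollification, there is a smooth vector field $Y$ with $\|Y-e_u\|_{C^0}\le C_\theta h^\theta$ and $\|Y\|_{C^j}\le C_\theta h^{\theta-j}$ for $j=1,2$. The field $Y_s=\varphi_{t-s}^*Y$ commutes with $\partial_s+X$. For $u=S_sf$ we thus have
$$(\partial_s+X-\nu\Delta)Y_su=-\nu[\Delta,Y_s]u.$$
The right side has norm at most $C_\theta e^{Ct}h^\theta(h\|u\|_{H^2}+\|u\|_{H^1})$. By Duhamel's formula and (5.1),
$$\|YS_tf\|\le\|Y_0f\|+C_\theta e^{Ct}h^\theta\|f\|_{H^1}.$$
Finally, $Y=e_u+O(h^\theta)$ and $Y_0=J_t^{-1}e_u+O(e^{Ct}h^\theta)$. ∎

Iterate the lemma with a fixed step $t_0$ for which $J_{t_0}\ge e^{\lambda t_0/2}$. If $\|f\|+h\|f\|_{H^1}\le C$, then (5.1) gives, for every $\theta<1$,
$$\|e_uS_tf\|\le Ce^{-\lambda t/2}\|e_uf\|+C_\theta h^{\theta-1}\qquad(t\ge0).\tag{5.2}$$

Call a $\nu$-dependent function $F$ ***u-regular*** if
$$\|F\|+h\|F\|_{H^1}=O(1)\quad\text{and}\quad\|F\|_u=O(\nu^{-\sigma})\ \text{ for every }\sigma>0.$$
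Define *s-regular* in the same way, using $\|\cdot\|_s$. By (5.2), $S_t$ preserves u-regularity, uniformly in $t\ge0$.

Call a quantity ***negligible*** if it is $O(\nu^\sigma)$ for some $\sigma>0$. All such bounds below are uniform in the unit vectors $f,g$.

### Typical and atypical time blocks

Let $\delta\in(0,\lambda/3)$ and $\varepsilon>0$ be small, and put $\tau=\varepsilon L$. We always take $\varepsilon$ so small that the finitely many errors of the form $he^{C\tau}$ below are negligible.

Fix $\omega\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. Using the Hilbert–Schmidt norm, set
$$\psi_0=\omega\Big(\frac{\log\|d\varphi_\tau\|_{\rm HS}-\chi\tau}{\delta\tau}\Big),\qquad\psi_1=1-\psi_0.$$
For small $\nu$ we have $\|\psi_i\|_{C^2}\le e^{C\tau}$ and, by (3.1),
$$|\log J_\tau-\chi\tau|\le3\delta\tau\ \text{ on }\operatorname{supp}\psi_0,\qquad|\log J_\tau-\chi\tau|\ge\delta\tau/2\ \text{ on }\operatorname{supp}\psi_1.\tag{5.3}$$
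By (F4), $\|\psi_1\|$ is negligible.

**Lemma 5.2.** *Let $F$ be u-regular.*

* (a) *$\|\psi_1F\|$ is negligible.*
* (b) *If $\int F\,dm$ is negligible and $G$ is s-regular, then $\langle S_\tau F,G\rangle$ is negligible.*

*Proof.* (a) We may assume that $F$ is supported in a flow box. Since $A$ does not depend on $z$,
$$\frac d{dx}\iint F^2\,dy\,dz=2\iint F\,(\partial_x+A\partial_z)F\,dy\,dz.$$
Hence $\sup_x\iint F^2\,dy\,dz\le C\|F\|_u^2$.

Let $Z$ be the set of $x$ whose weak stable plaque meets $\operatorname{supp}\psi_1$. By bounded distortion, $|\log J_\tau-\chi\tau|>\delta\tau/4$ on the whole of each such plaque. By (F4), $|Z|$ is negligible. So is $\|\psi_1F\|^2\le C|Z|\,\|F\|_u^2$.

(b) We may assume $\int F\,dm=0$. Let $g$ have mean zero and $\|g\|_{H^1}\le1$. By (2.2) for $-X$,
$$\langle S_\tau F,g\rangle=\langle F,g\circ\varphi_\tau\rangle+O(he^{C\tau}).$$
We have $\|g\circ\varphi_\tau\|_s\le C$, and $\|g\circ\varphi_\tau\|_{H^{-1}}\le Ce^{-\gamma\tau}$ by (F3). Proposition 4.1 with $R=e^{\gamma\tau/2}$ shows that the right side is negligible.

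Thus $\|S_\tau F\|_{H^{-1}}=O(\nu^\sigma)$ for some $\sigma>0$. Since $S_\tau F$ is u-regular, a second application of Proposition 4.1, with $R=\nu^{-\sigma/2}$, proves (b). ∎

Put $T_i=S_\tau\psi_i$, where $\psi_i$ acts by multiplication. These are positivity-preserving contractions, and $S_\tau=T_0+T_1$. Give the letters $0$ and $1$ the weights
$$\ell_0=\chi-3\delta,\qquad\ell_1=\lambda-3\delta.$$
For small $\nu$, $J_\tau\ge e^{\ell_i\tau}$ on $\operatorname{supp}\psi_i$. Call a word in these letters ***long*** if its total weight is at least $1/(2\varepsilon)$. Word lengths will be independent of $\nu$.

**Lemma 5.3.** *There is an integer $n_0$, independent of $\delta$ and $\varepsilon$, with the following property. Suppose that $i_1\dots i_j$ is long, $\|f\|\le1$, and $F=T_{i_j}\cdots T_{i_1}f$. Then $S_tF$ and $S_t|F|$ are u-regular for $t\ge n_0\tau$.*

*Proof.* By (5.1), each $F_k=T_{i_k}\cdots T_{i_1}f$ with $k\ge1$ has $H^1$ norm at most $Ch^{-1}$. Apply Lemma 5.1 to $\psi_{i_{k+1}}F_k$ with $\theta=1-\varepsilon$, so that $h^{\theta-1}\le e^\tau$. For small $\nu$ we obtain
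$$\|e_uF_{k+1}\|\le e^{-\ell_{i_{k+1}}\tau}\|e_uF_k\|+e^{C\tau}.$$
Since the word is long, $h^{-1}e^{-(\ell_{i_2}+\dots+\ell_{i_j})\tau}\le e^{\chi\tau}$. Hence $\|e_uF\|\le e^{C_1\tau}$ for small $\nu$, where $C_1$ depends only on $M$ and $X$. The function $|F|$ satisfies the same bounds. Choose $n_0\ge2C_1/\lambda$ and apply (5.2). ∎

**Lemma 5.4.** *Suppose that $i_j=1$ and that one of the words $i_1\dots i_{j-n_0-1}$ and $i_{j+n_0+1}\dots i_n$ is long. Then $\|T_{i_n}\cdots T_{i_1}\|$ is negligible.*

*Proof.* In the first case put $F=T_{i_{j-n_0-1}}\cdots T_{i_1}f$, with $\|f\|\le 1$. By positivity,
$$|\psi_1T_{i_{j-1}}\cdots T_{i_{j-n_0}}F|\le\psi_1S_{n_0\tau}|F|.$$
The right side has negligible norm by Lemmas 5.3 and 5.2(a).

For the second case we reverse time. If $u=S_sf$, then
$$(\partial_s+X-\nu\Delta)\big((U_s\psi_i)u\big)=-\nu\big(2\nabla U_s\psi_i\cdot\nabla u+u\,\Delta U_s\psi_i\big).$$
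Put $\tilde\psi_i=U_\tau\psi_i$. Duhamel's formula and (2.1) give $\|\tilde\psi_iS_\tau-S_\tau\psi_i\|\le Che^{C\tau}$. Therefore, in operator norm,
$$T_i^*=\tilde T_i+O(he^{C\tau}),\qquad\tilde T_i=S_\tau^*\tilde\psi_i.\tag{5.4}$$
We have $\|\tilde\psi_i\|_{C^2}\le e^{C\tau}$, and by (3.1) the cutoffs $\tilde\psi_i$ satisfy (5.3) for the flow of $-X$. So the preceding arguments apply to $\tilde T_i$, with $E^u$ and $E^s$ exchanged. Apply the first case to $\tilde T_{i_1}\cdots\tilde T_{i_n}$. ∎

### Conclusion

Let $c>c_*$. Choose $\delta$ so that $\ell=\min\{\ell_0,2\ell_1\}$ satisfies $c\ell>1$. Put $n=\lfloor c/\varepsilon\rfloor$ and $n_1=\lceil1/(2\varepsilon\ell_0)\rceil$. Choose $\varepsilon$ so small that
$$\tfrac12(n-1)\ell-n_0\chi\ge\frac1{2\varepsilon},\qquad n\ge2n_1+2n_0+1.\tag{5.5}$$

Expand $S_{n\tau}=(T_0+T_1)^n$ into $2^n$ terms. Consider a word containing the letter $1$, with first and last occurrences $j_-\le j_+$. The weight of the letters before $j_+$ plus the weight of the letters after $j_-$ is at least
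$$(j_--1)\ell_0+2(j_+-j_-)\ell_1+(n-j_+)\ell_0\ge(n-1)\ell.$$
By (5.5), one of these two subwords remains long after any $n_0$ letters are removed. By Lemma 5.4, every word containing a $1$ therefore contributes a negligible operator. In particular,
$$\big\|S_{n\tau}-T_0^{n_1}S_{(n-2n_1)\tau}T_0^{n_1}\big\|\quad\text{is negligible.}$$

Let $f,g$ be unit vectors with $\int f\,dm=0$, and set
$$F=S_{(n-2n_1-n_0-1)\tau}T_0^{n_1}f,\qquad G=S^*_{n_0\tau}\tilde T_0^{n_1}g.$$
By (5.4), $\langle S_{n\tau}f,g\rangle-\langle S_\tau F,G\rangle$ is negligible. By Lemma 5.3 and (5.5), $F$ is u-regular and $G$ is s-regular. Each application of $T_0$ changes the mean by at most $\|\psi_1\|$, so $\int F\,dm$ is negligible. Lemma 5.2(b) now shows that $N_\nu(n\tau)$ is negligible.

Hence $N_\nu(cL)\le\nu^\sigma$ for some $\sigma>0$ and all small $\nu$. By the semigroup property,
$$N_\nu(t)\le\nu^{\sigma\lfloor t/(cL)\rfloor}\le\nu^{-\sigma}e^{-\sigma t/c}.$$
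This is part 1, with $\beta=\sigma/c$. ∎

## 6. Proof of Theorem A, part 2

This section does not use orientability, so we work on $M$ itself. Put $t=cL/2$. At least one of the following two cases applies.

**Case $c<1/\chi$.** Fix a smooth mean-zero $f$ with $\|f\|=1$. With $\tau$ and $\psi_i$ as in §5, define
$$F_0=f,\qquad F_{j+1}=U_\tau(\psi_0F_j),\qquad0\le j<n=\lceil c/(2\varepsilon)\rceil.$$
Then $\|F_j\|_\infty\le\|f\|_\infty$, so $\|\psi_1F_j\|\to0$ and $\|F_n\|\to1$. By (3.1) and (5.3), for small $\nu$,
$$\|\nabla F_{j+1}\|_\infty\le e^{(\chi+4\delta)\tau}\|\nabla F_j\|_\infty+e^{C\tau}.$$
Thus $\|F_j\|_{H^1}\le Ce^{C\tau+(\chi+4\delta)t}$. By (2.2),
$$\|S_\tau F_j-F_{j+1}\|\le\|\psi_1F_j\|+Che^{C\tau+(\chi+4\delta)t}.$$
Since $c\chi<1$, the right side tends to $0$ if $\delta$ and $\varepsilon$ are small enough. Hence $\|S_{n\tau}f-F_n\|\to0$, and so $\|S_tf\|\to1$.

The same argument for $-X$ gives $\|S_t^*f\|\to1$. Consequently
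$$\|S_tS_t^*f-f\|^2\le2-2\|S_t^*f\|^2\to0,$$
and
$$N_\nu(2t)\ge\|S_{2t}S_t^*f\|\ge\|S_tf\|-o(1)\to1.$$

**Case $c<1/(2\lambda)$.** Choose $\delta>0$ with $(\lambda+2\delta)c<1/2$. Then
$$\nu^{1/4}e^{(\lambda+2\delta)t}\to0.\tag{6.1}$$
Apply the ergodic theorem, in both time directions, to an ergodic measure attaining $\lambda$. By (3.1) we get a point $p$ with $\|d\varphi_s(p)\|\le Ce^{(\lambda+\delta)|s|}$ for all $s\in\mathbb R$.

Since $\log J_s$ is the orbit integral of a continuous function, there is $r_0>0$ such that
$$\|d\varphi_s(q)\|\le Ce^{(\lambda+2\delta)|s|}\tag{6.2}$$
whenever the orbits of $q$ and $p$ stay within distance $r_0$ between times $0$ and $s$. By (6.1) and a continuity argument, (6.2) holds for all $|s|\le t$ and all $q$ in the ball of radius $\nu^{1/4}$ about $p$.

Choose a mean-zero $f$ supported in this ball, with $\|f\|=1$ and $\|\nabla f\|\le C\nu^{-1/4}$. By (2.2), (6.2) and (6.1),
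$$\|S_{2t}U_{-t}f-U_tf\|^2\le\frac\nu2\int_{-t}^t\|\nabla U_sf\|^2ds\le C\nu^{1/2}e^{2(\lambda+2\delta)t}\to0.$$
Hence $N_\nu(2t)\to1$. ∎
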